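\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cu}[1]{\llbracket#1\rrbracket}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Simplicial complexes as singular sets]{Every finite simplicial complex arises as the singular set of a calibrated area-minimizing current}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
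Let $d\ge3$. We show that every finite simplicial complex of dimension at most $d-2$ is the singular set of a calibrated $d$-dimensional current, in a suitable smooth metric, on any closed manifold of dimension $n\ge 2d$ with $b_d\neq0$. If $n>2d$ or $d=3$, the same holds for every closed subset of such a complex. For graphs the metric need not be altered: every straight-line graph in $\R^6$ is the interior singular set of a special Lagrangian current in the Euclidean metric. In ambient dimension $5$, the singular set of a smoothly calibrated $3$-cycle is a $1$-manifold, so dimension $6$ is optimal for graphs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By an area-minimizing surface we mean an area-minimizing integral current. Almgren \cite{A} and De Lellis--Spadaro \cite{DS} proved that such a surface of dimension $d$ is smooth away from a closed set of Hausdorff dimension at most $d-2$. That set is now known to be countably $(d-2)$-rectifiable, by work of De Lellis--Minter--Skorobogatova and of Krummel--Wickramasekera (see \cite{DMS,KW} and the references there). These theorems say little about its topology, and one would like to know which spaces actually occur.

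Liu \cite{L1} showed that every finite graph is the singular set of a calibrated $3$-dimensional surface in any closed $6$-manifold with $b_3\ne0$, for a suitable smooth metric. In \cite{L3} he extended this to compact subsets of a graph that contain a neighborhood of every vertex. In higher dimensions he realized closed subsets of disjoint manifolds of dimension at most $d-2$ \cite{L2,L4}, and the intersection patterns of certain products with orthogonal subtori \cite{L3}. In codimension one, Simon \cite{S} realized arbitrary closed subsets of a linear subspace, and his hypersurfaces are shown to be minimizing in \cite{L5}. To our knowledge, arbitrary branching has so far been obtained only for singular sets of dimension one. Our main theorem obtains it in all dimensions.

\begin{thm}\label{main}
Let $d\ge3$ and $n\ge2d$. Let $M^n$ be a closed connected smooth manifold, orientable or not. Let $\alpha\in H_d(M;\Z)$ be a non-torsion class represented by a map from a closed oriented manifold. Let $K$ be a nonempty closed subset of a finite simplicial complex $X$ with $\dim X\le d-2$. If $n=2d$, assume that $K=X$ or that $d=3$.

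Then $M$ has a smooth metric and a smooth calibration that calibrates a multiplicity one cycle $T$ in the class $\alpha$, with $\Sing T$ homeomorphic to $K$. The regular set of $T$ is connected, and $T$ is the only area-minimizer in $\alpha$.
\end{thm}

\begin{rem}
By Thom \cite{T}, every class has a positive multiple represented by a manifold, and for $d\le6$ no multiple is needed. So a suitable $\alpha$ exists whenever $b_d(M)\ne0$. Combining the theorem with Almgren's bound gives a characterization for $d\ge3$: \emph{a nonempty finite simplicial complex is homeomorphic to the singular set of a $d$-dimensional area-minimizing cycle if and only if its dimension is at most $d-2$.}
\end{rem}

The metric in \cite{L1} is modified along every edge of the graph. This turns out to be unnecessary.

\begin{thm}\label{flat}
\begin{enumerate}
\item Let $G\subset\R^6$ be a nonempty finite union of closed line segments and points. There is a compactly supported area-minimizing $3$-current in Euclidean $\R^6$, with smooth boundary, whose interior singular set is exactly $G$. It is special Lagrangian for some orthogonal complex structure.
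\item Every finite graph is homeomorphic to the singular set of an associative current without boundary in Euclidean $\R^7$.
\item Let $M^6$ be closed and connected, let $\alpha\in H_3(M;\Z)$ be non-torsion, and let $G$ be as in \textup{(1)}. Then $\alpha$ contains a calibrated cycle with singular set a copy of $G$, in a smooth metric that is flat near $G$. Near $G$ the calibration is the standard special Lagrangian form.
\end{enumerate}
\end{thm}

Section 6 of \cite{L1} asks whether a given straight-line graph in $\R^6$ can be made a singular set, and reduces the question to finding suitable cones and planes at each vertex. Part (1) answers it for all such graphs. In a related direction, Dimler and Gaia \cite{DG} construct special Lagrangians in flat space with several isolated singularities.

For $d=3$ the ambient dimension in Theorem \ref{main} cannot be lowered.

\begin{thm}\label{five}
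Let $T$ be a $3$-dimensional integral cycle in a Riemannian $5$-manifold, calibrated by a smooth form. Then $\Sing T$ is a smooth, properly embedded $1$-manifold without boundary, possibly empty.
\end{thm}

Minimizing hypersurfaces in $4$-manifolds are smooth. Hence all finite graphs occur as singular sets of smoothly calibrated $3$-cycles in ambient dimension $n$ exactly when $n\ge6$.

\begin{rem}
For $d\ge4$ we do not determine the least possible $n$, but we come within three of it. Indeed, the $(d-2)$-skeleton of the $(2d-2)$-simplex is simply connected and does not embed in $\R^{2d-4}$ (van Kampen--Flores, see \cite{M}). It therefore embeds in no torus of dimension less than $2d-3$. We also leave open the case of general closed subsets when $n=2d\ge8$. Theorem \ref{five} says nothing about minimizers that have no smooth calibration. For the sets they treat, \cite{L3,L4} also cover torsion classes and can reach codimension $3$, which we do not.
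\end{rem}

\subsection{Sketch of the proof}
Put $k=d-2$. We first write $K$ as the set where finitely many Lagrangian graphs $L_j\subset\C^k$ meet, up to some isolated accidental crossings. We then thicken each $L_j$ to a $d$-dimensional sheet in $\C^k\times\C^2$, using a different special Lagrangian plane of $\C^2$ for each $j$. The sheets meet only where the $L_j$ do.

Arbitrarily many sheets may pass through one point, and they must be calibrated simultaneously. We solve the special Lagrangian equation to infinite order along each $L_j$. This is a formal version of the Cauchy problem of Harvey and Lawson \cite{HL}. The sheets move apart linearly as they leave $\C^k$, so the remaining errors can be cut off sheet by sheet and absorbed into a smooth Hermitian metric. Absorbing infinitely flat errors into the metric is an idea from Simon's work \cite{S}, and keeping a special Lagrangian form while changing the metric comes from \cite{L1}. The accidental crossings are removed by sliding groups of sheets past one another. Liu \cite{L2} used an additional direction to separate two sheets, and we do something similar when $n>2d$.

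Theorem \ref{flat} rests on a simple observation. A cone with vertex $p$ containing the ray through $q$, and a cone with vertex $q$ containing the ray through $p$, share the segment $[p,q]$. In general position they share nothing else nearby, so no gluing is needed. This refines ideas credited in \cite{L1} to Bryant (a cone can meet a plane in a ray) and De Lellis (use an oppositely directed copy).

Sections \ref{complex} and \ref{graph} give these two local constructions. Section \ref{global} places them on closed manifolds by Zhang's method \cite{Z}. Section \ref{dimfive} proves Theorem \ref{five}.

\section{Notations and basic definitions}

\subsection{Currents and calibrations}
We follow \cite{F} for currents. A point of $\spt T\setminus\spt\partial T$ is regular if near it $T$ is an integer multiple of a smooth embedded submanifold. The other points of $\spt T\setminus\spt\partial T$ form $\Sing T$. A calibration is a smooth closed form of comass at most one. A current it calibrates minimizes area among homologous currents \cite{HL}.

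On $\C^d$ let $J$ be the complex structure, $\omega$ the standard K\"ahler form and $\Omega=dz_1\wedge\dots\wedge dz_d$. By \cite[Section III.1]{HL}, $\re\Omega$ has comass one and calibrates every oriented Lagrangian plane on which $\Omega$ is real and positive. The same is true for any Hermitian inner product of determinant one, since an element of $SL(d,\C)$ carries it to the standard one.

\subsection{Layered sets}
\begin{defn}
A nonempty compact metric space $K$ is \emph{$k$-layered} if there are a continuous map $\pi:K\to\R^k$ and closed sets $K_1,\dots,K_N$ covering $K$ such that $\pi$ is injective on each $K_j$.
\end{defn}

A finite complex of dimension at most $k$ is $k$-layered. Indeed, send its vertices to points in general position, extend linearly, and cover by the closed simplices. Nonempty closed subsets of layered sets are layered. For $n>2d$ we will prove Theorem \ref{main} for every $(d-2)$-layered $K$.

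\subsection{Local models}
\begin{defn}\label{model}
A \emph{local model} in $\R^n$ consists of an open set $U\subset\R^n$, a metric $g_0$ on $U$, an exact calibration $\phi_0$ of degree $d$, and a compact set $K\sqcup Y\subset U$ such that:
\begin{itemize}
\item $K$ is compact and lies in a finite union of submanifolds of dimension at most $d-2$;
\item $Y$ is an oriented $d$-dimensional submanifold with compact boundary, finite volume and finitely many components, and is calibrated by $\phi_0$;
\item $\partial\cu{Y}=\cu{\partial Y}$ and $\Sing\cu{Y}=K$;
\item $\partial Y$ bounds an abstract compact oriented manifold.
\end{itemize}
\end{defn}

\section{Creating a complex of singularities}\label{complex}

Throughout this section $k=d-2\ge1$.

\begin{prop}\label{local}
There is a local model in $\R^n$ with singular set homeomorphic to $K$ in each of the following cases:
\begin{enumerate}
\item $n>2d$ and $K$ is $k$-layered;
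\item $n=2d$ and $K$ is a nonempty finite complex of dimension at most $k$;
\item $n=6$, $d=3$ and $K$ is a nonempty closed subset of a finite graph.
\end{enumerate}
\end{prop}

\subsection{Step 1: Lagrangian graphs with prescribed intersections}
Fix $\pi$ and $K_1,\dots,K_N$. We list each member of the cover twice, so that every point of $K$ lies in at least two of the $K_j$. For $j\ne l$ put
\[
Z_{jl}=\pi(K_j\cap K_l).
\]
For $t\in\R^k$, write $j\sim_t l$ if $j=l$ or $t\in Z_{jl}$. This is an equivalence relation, because each $K_j$ has at most one point over $t$.

\begin{lem}\label{potentials}
There are smooth functions $u_1,\dots,u_N$ on $\R^k$ such that, for $j\neq l$, we have $\nabla u_j=\nabla u_l$ on $Z_{jl}$, and every point of
\[
A_{jl}=\{t\notin Z_{jl}:\nabla u_j(t)=\nabla u_l(t)\}
\]
is isolated. In cases \textup{(2)} and \textup{(3)}, for a suitable choice of $\pi$ and of the cover, the sets $A_{jl}$ can be made finite.
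\end{lem}

\begin{proof}
For $I\subset\{1,\dots,N\}$ let $Z_I=\bigcup_{j\in I,\,l\notin I}Z_{jl}$. Choose a smooth $f_I\ge0$ with zero set $Z_I$, and note that $\nabla f_I=0$ on $Z_I$. For affine functions $a_I$ on $\R^k$, set
\[
u_j=\sum_{I\ni j}a_If_I .
\]
Only sets $I$ containing exactly one of $j,l$ contribute to $u_j-u_l$. For these $Z_{jl}\subset Z_I$, so $\nabla u_j=\nabla u_l$ on $Z_{jl}$.

Suppose $t\notin Z_{jl}$, and let $I$ be the $\sim_t$ class of $j$. Then $l\notin I$ and $f_I(t)>0$. Adding to $a_I$ an affine function $a$ with $a(t)=0$ changes $\nabla(u_j-u_l)(t)$ by $f_I(t)\nabla a$, which is an arbitrary vector. So the map
\[
\big(t,(a_I)_I\big)\mapsto\nabla(u_j-u_l)(t)
\]
is a submersion over $\R^k\setminus Z_{jl}$. By Sard's theorem, for almost every $(a_I)_I$, all points of all the $A_{jl}$ are nondegenerate critical points of $u_j-u_l$. In particular they are isolated.

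In case (2), take $\pi$ linear on simplices and cover by the simplices. Each $Z_{jl}$ is then empty or is a polytope $\{\lambda_1\ge0,\dots,\lambda_r\ge0\}$ with $\lambda_m$ affine. Put $\theta(s)=e^{-1/s}$ for $s>0$ and $\theta(s)=0$ otherwise. The polytope is the zero set of $\sum_m\theta(-\lambda_m)$, and we take each $f_I$ to be a product of such functions. The sets $A_{jl}$ are now definable in the real exponential field. By Wilkie's theorem \cite{W} this structure is o-minimal, so definable sets have finitely many connected components \cite{D}. Hence each $A_{jl}$ is finite.

In case (3), discard the vertices not in $K$ and the edges that miss $K$. Shrink each remaining edge to the smallest closed subinterval containing its intersection with $K$. We obtain a finite graph $X\supset K$ all of whose vertices lie in $K$. Apply case (2) to $X$.

Let $e$ be an edge, listed with indices $j$ and $\bar j$, and let $E$ be the interior of the interval $\pi(e)$. Add to the derivative $u_j'$ a smooth function $h\ge0$ that is positive exactly on the open set $\pi(e\setminus K)\subset E$. By summing bump functions with small coefficients, we can make $|h|+|h'|$ smaller on $E$ than any given positive continuous function.

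For $l\ne j,\bar j$, the set $Z_{jl}$ misses $E$, and $u_j'-u_l'$ has finitely many zeros off $Z_{jl}$, all simple. This remains true if $h$ is small enough. The difference $u_j'-u_{\bar j}'$ becomes $h$ on $\pi(e)$ and is unchanged elsewhere, so its zeros in $\pi(e)$ form $\pi(K\cap e)$. Treat the edges one at a time in this way, and finally intersect each member of the cover with $K$.
\end{proof}

\subsection{Step 2: Thickening the graphs}
Write points of $\C^d=\C^k\times\C^2$ as $(t+iy,\xi)$. Fix $\rho$ with $\pi(K)\subset\{|t|<\rho\}$, and define
\begin{align*}
L_j&=\{(t+i\nabla u_j(t),0):|t|\le\rho\},\\
D_\delta&=\{(t,x)\in\R^k\times\R^2:|t|^2/\rho^2+|x|^2/\delta^2\le1\}.
\end{align*}
Choose distinct angles $\theta_1,\dots,\theta_N\in[0,\pi)$. Let $R_j\in SU(d)$ act as the identity on $\C^k$ and as $\operatorname{diag}(e^{i\theta_j},e^{-i\theta_j})$ on $\C^2$. The planes $R_j\R^2\subset\C^2$ are pairwise transverse. So for some $\varepsilon>0$ the cones $\mathcal C_j(2\varepsilon)$ meet pairwise only at $0$, where
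\[
\mathcal C_j(c)=\{R_j(x+ix'):x,x'\in\R^2,\ |x'|\le c|x|\}.
\]
Multiplying all the $u_j$ by one positive constant does not affect Lemma \ref{potentials}. We may therefore assume that $D^2u_j$ is as small as we like on $\{|t|\le2\rho\}$.

\begin{lem}\label{sheets}
For small $\delta$ there are smooth maps $\eta_j$, from a neighborhood of $D_\delta$ to $\R^d$, such that the embeddings $\sigma_j(w)=R_j(w+i\eta_j(w))$, $w=(t,x)$, satisfy:
\begin{enumerate}
\item $\sigma_j(t,0)=(t+i\nabla u_j(t),0)$;
\item the $\xi$-component of $\sigma_j(t,x)$ lies in $\mathcal C_j(\varepsilon)$;
\item $\sigma_j^*\Omega$ is a positive multiple of $dt\wedge dx$;
\item $\sigma_j^*\omega$ vanishes to infinite order along $\{x=0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Drop the index $j$. For a real symmetric matrix $H$, the quantity $\im\det(I+iH)$ is an affine function of the entry $H_{x_1x_1}$, with coefficient $1$ at $H=0$. So for small Hessians the equation $\im\det(I+iD^2v)=0$ is equivalent to
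\begin{equation}\label{cauchy}
v_{x_1x_1}=\mathcal F(\text{the other second derivatives of }v),
\end{equation}
with $\mathcal F$ smooth and $\mathcal F(0)=0$.

We look for $v=v(t,x_1)$ with $v=u$ and $v_{x_1}=0$ on $\{x_1=0\}$. The right side of \eqref{cauchy} involves at most one derivative in $x_1$. Differentiating \eqref{cauchy} repeatedly therefore determines each $\partial_{x_1}^mv(t,0)$ as a smooth function of $t$. By Borel's lemma there is a smooth $v$ with these derivatives. Then $D^2v$ is small near $\{x_1=0\}$, and
\[
\mathcal E=\im\det(I+iD^2v)
\]
vanishes to infinite order there.

Put $\eta=\nabla v+\psi\,\partial_{x_1}$, with $\psi$ to be chosen. The determinant is linear in the $x_1$-row, so
\[
\im\det(I+iD\eta)=\mathcal E+V\cdot\nabla\psi,
\]
where $V$ is the real part of the vector of cofactors of $I+iD^2v$ along that row. The field $V$ is close to $\partial_{x_1}$. Solve $V\cdot\nabla\psi=-\mathcal E$, with $\psi=0$ on $\{x_1=0\}$, by integrating along the flow of $V$. Differentiating this equation shows inductively that $\psi$ vanishes to infinite order on $\{x_1=0\}$.

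Now (1) holds by construction. The $x$-components of $\eta$ vanish at $x=0$ and have small derivative, which gives (2). The determinant $\det(I+iD\eta)$ is real and close to $1$, which gives (3). Finally $\sigma^*\omega=\pm\,d\psi\wedge dx_1$, which gives (4).
\end{proof}

Put $\Sigma_j=\sigma_j(D_\delta)$. The $\xi$-component of $\sigma_j(t,x)$ has length at least $|x|$. Together with (2) this gives
\begin{equation}\label{meet}
\Sigma_j\cap\Sigma_l=L_j\cap L_l\qquad(j\ne l).
\end{equation}

\subsection{Step 3: Producing the metric}

\begin{lem}\label{metric}
After decreasing $\delta$, there is a smooth Hermitian metric $g_1$ on an open set $U_1\supset\bigcup_j\Sigma_j$ in which $\re\Omega$ has comass one and calibrates every $\Sigma_j$.
\end{lem}

\begin{proof}
By Lemma \ref{sheets}(3), each tangent plane $P$ of $\Sigma_j$ satisfies $\C^d=P\oplus JP$. A $2$-form $b$ on $P$ extends to the real $J$-invariant form
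\[
\widehat b(v+Jv',w+Jw')=b(v,w)+b(v',w'),\qquad v,v',w,w'\in P.
\]
This extension is linear in $b$ and smooth in $P$.

Let $\kappa$ be a cutoff function equal to $1$ on $D_\delta$ and compactly supported in the domain of $\eta_j$. Define a $(1,1)$-form $\gamma_j$ on $\C^d$ as follows. At the point $R_j(w+iw')$, with $w,w'\in\R^d$, it is $\kappa(w)$ times the extension of the restriction of $\omega$ to the tangent plane of the sheet at $\sigma_j(w)$. Since $|x|\le|\xi|$, Lemma \ref{sheets}(4) shows that every derivative of $\gamma_j$ is $O(|\xi|^m)$ for every $m$, uniformly.

Let $\chi_j$ be smooth and homogeneous of degree zero on $\C^2\setminus\{0\}$, equal to $1$ on $\mathcal C_j(\varepsilon)$ and supported in $\mathcal C_j(2\varepsilon)$. Its derivatives of order $r$ are $O(|\xi|^{-r})$. Hence
\[
\omega'=\omega-\sum_j\chi_j(\xi)\gamma_j
\]
extends to a smooth $(1,1)$-form on $\C^d$ that equals $\omega$ along $\{\xi=0\}$. It is positive on $U_1=\{|\xi|<r_1\}$ for some $r_1>0$. Decrease $\delta$ so that the sheets lie in $U_1$.

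On $\Sigma_j\setminus L_j$ we have $\chi_j=1$ and $\chi_l=0$ for $l\neq j$. So $\omega'$ restricts to zero there, and by continuity on all of $\Sigma_j$. Let $g_1$ be the conformal multiple of $\omega'(\cdot,J\cdot)$ with Hermitian determinant one. Each $\Sigma_j$ is Lagrangian for $g_1$, and $\Omega$ is real and positive on it. This proves the lemma. The form $\omega'$ need not be closed, since only $\re\Omega$ has to be.
\end{proof}

\subsection{Step 4: Removing the accidental crossings}
An \emph{accidental crossing} is a triple $(p,j,l)$ with $j\ne l$ and $p\in L_j\cap L_l$, such that the $t$-coordinate of $p$ is not in $Z_{jl}$. By Lemma \ref{potentials} and \eqref{meet}, such a $p$ is isolated in $\Sigma_j\cap\Sigma_l$. There are countably many accidental crossings, and finitely many in cases (2) and (3).

\begin{lem}\label{separate}
There are smooth functions $F_1,\dots,F_N$ on $\C^d$, as small as we like in $C^1$, and a smooth $1$-form $\lambda$ such that:
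\begin{enumerate}
\item $F_j=F_l$ at $\sigma_j(t,0)$ whenever $t\in Z_{jl}$;
\item $F_j(p)\ne F_l(p)$ for every accidental crossing $(p,j,l)$;
\item $\lambda$ and $dF_j$ have the same restriction to $\Sigma_j$, for every $j$.
\end{enumerate}
If there are only finitely many accidental crossings, then in \textup{(1)} the two functions agree near the point.
\end{lem}

\begin{proof}
Enumerate the accidental crossings by $\nu=1,2,\dots$. Let $(p,j,l)$ be the $\nu$-th, let $t$ be the $t$-coordinate of $p$, and let $I_\nu$ be the $\sim_t$ class of $j$. Then $l\notin I_\nu$. For $m\in I_\nu$ and $m'\notin I_\nu$ we have $t\notin Z_{mm'}$. So we can choose an open ball $B_\nu$ about $p$ such that, for all these pairs,
\[
\Sigma_m\cap\Sigma_{m'}\cap B_\nu\subset\{p\}
\]
and the $t$-projection of $B_\nu$ misses $Z_{mm'}$.

Take $\zeta_\nu\in C_c^\infty(B_\nu)$ equal to $1$ near $p$. The sets $\bigcup_{m\in I_\nu}\Sigma_m$ and $\bigcup_{m\notin I_\nu}\Sigma_m$ meet $\spt d\zeta_\nu$ in disjoint compact sets. Let $\tau_\nu$ be a smooth function equal to $1$ on the first and $0$ on the second. Put
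\[
F_m=\sum_{\nu:\,m\in I_\nu}c_\nu\zeta_\nu,\qquad \lambda=\sum_\nu c_\nu\tau_\nu\,d\zeta_\nu .
\]
Here $0\le c_\nu\le\varepsilon_\nu$, and the $\varepsilon_\nu>0$ decay so fast that the sums converge in $C^\infty$ and the $F_m$ are small in $C^1$.

Properties (1) and (3) hold term by term. Each term of $F_j-F_l$ even vanishes near the point in (1), which gives the last assertion. At the $\nu$-th crossing, $F_j(p)-F_l(p)$ equals $c_\nu$ plus a quantity independent of $c_\nu$. So if the $c_\nu$ are independent and uniformly distributed in $[0,\varepsilon_\nu]$, then (2) holds almost surely.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
We construct $U$, $g_0$, $\phi_0$ and calibrated embeddings $\sigma_j':D_\delta\to U$ with the following property. For $j\neq l$,
\begin{equation}\label{exact}
\sigma_j'(t,x)=\sigma'_l(t',x')\iff x=x'=0\ \text{ and }\ t=t'\in Z_{jl}.
\end{equation}

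\emph{The case $n>2d$.} On $U=U_1\times\R\times\R^{n-2d-1}$, with coordinates $(p,s,s')$, let
\[
g_0=g_1+(ds-\lambda)^2+|ds'|^2,\qquad\sigma_j'=(\sigma_j,F_j\circ\sigma_j,0),
\]
and let $\phi_0$ be the pullback of $\re\Omega$ by the projection to $U_1$. The projection does not increase lengths. By Lemma \ref{separate}(3) it is an isometry on each new sheet. Hence $\phi_0$ is an exact calibration that calibrates the new sheets. Property \eqref{exact} follows from \eqref{meet} and Lemma \ref{separate}(1),(2).

\emph{The case $n=2d$.} Now there are finitely many accidental crossings. Fix a unit vector $e\in\{0\}\times\C^2$, and consider the diffeomorphisms $\Psi_j(p)=p+F_j(p)e$ of $\C^d$. They preserve the $\C^k$-coordinate. So by Lemma \ref{separate}, $\Psi_j(L_j)\cap\Psi_l(L_l)$ consists exactly of the points $\Psi_j\sigma_j(t,0)$ with $t\in Z_{jl}$, and $\Psi_j^{-1}=\Psi_l^{-1}$ near this set.

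By compactness there are small open neighborhoods $O_j\subset U_1$ of $L_j$ such that $\Psi_j^{-1}=\Psi_l^{-1}$ on $\Psi_j(O_j)\cap\Psi_l(O_l)$ for all $j,l$. These inverses define a single local diffeomorphism
\[
\Theta:U=\bigcup_j\Psi_j(O_j)\to U_1 .
\]
Decrease $\delta$ so that $\Sigma_j\subset O_j$. Put $g_0=\Theta^*g_1$, $\phi_0=\Theta^*\re\Omega$ and $\sigma_j'=\Psi_j\circ\sigma_j$. The new sheets are calibrated. If $q$ lies on the new sheets $j$ and $l$, then $\Theta(q)\in\Sigma_j\cap\Sigma_l=L_j\cap L_l$, so $q\in\Psi_j(L_j)\cap\Psi_l(L_l)$. This gives \eqref{exact}.

\emph{Conclusion.} Send $a\in K_j$ to $\sigma_j'(\pi(a),0)$. By \eqref{exact} this is a well-defined continuous map on $K$. It is injective by \eqref{exact} and the injectivity of $\pi$ on each $K_j$. Its image $K'$ is exactly the set of points lying on at least two sheets. At such a point two smooth $d$-discs meet, in their interiors, in a set of dimension at most $d-2$. Their union is not contained in a $d$-dimensional submanifold, so the point is singular.

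Let $Y=\bigcup_j\sigma_j'(D_\delta)\setminus K'$. A closed subset of a codimension two submanifold does not disconnect a disc, so $Y$ has $N$ components. Its boundary is a union of spheres. All conditions of Definition \ref{model} now hold.
\end{proof}

\section{Creating a graph of singularities in flat space}\label{graph}

We use the cone
\[
C=\{z\in\C^3:|z_1|=|z_2|=|z_3|,\ z_1z_2z_3\in[0,\infty)\}.
\]
It is smooth away from $0$, is calibrated by $\re\Omega$ \cite[Section III.3]{HL}, and contains $v_0=(1,1,1)/\sqrt3$.

We treat $n=6$ with the group $\Gamma=SU(3)$, and $n=7$ with the group $\Gamma=G_2$. The associative calibration on $\R^7=\C^3\oplus\R$ is $G_2$-invariant and restricts to $\re\Omega$ on $\C^3$ \cite[Chapter IV]{HL}. So in both cases all $\Gamma$-images of $C$, and their translates, are calibrated by one constant form. The group $\Gamma$ is transitive on unit vectors. The stabilizer of $v_0$ fixes $E_0=\C v_0$ (for $n=6$) or $E_0=\R v_0$ (for $n=7$) pointwise, and is transitive on the spheres about $0$ in $E_0^\perp$.

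\subsection{Placing the cones}
Write $G\subset\R^n$ as a union of maximal segments and isolated points. For each maximal segment $[p,q]$ introduce two indices $a$, one with $(p_a,v_a)=\big(p,\frac{q-p}{|q-p|}\big)$ and one with $p$ and $q$ exchanged. For each isolated point $p_a$ introduce one index, with a generic unit vector $v_a$. Put
\[
\ell_a=p_a+\R v_a,\qquad H_a=\{h\in\Gamma:hv_0=v_a\},\qquad C_a=p_a+h_aC\quad(h_a\in H_a).
\]
The affine space $E_a=p_a+h_aE_0$ and the set $C_a\cap E_a$ do not depend on $h_a$. For $n=7$, the set $C_a\cap E_a$ is the \emph{marked ray} $p_a+[0,\infty)v_a$. For $n=6$, it consists of the marked ray and its two rotations by $\pm2\pi/3$ in the complex line $E_a$.

\begin{lem}\label{generic}
For almost every choice of $(h_a)$ and all $a\neq b$, the set $(C_a\cap C_b)\setminus(E_a\cap E_b)$ is finite if $n=6$ and empty if $n=7$. Moreover, $C_a\cap G\subset E_a$ for all $a$.
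\end{lem}

\begin{proof}
All sets in this proof are semialgebraic. Fix $z\notin E_a$. We claim that $\{h\in H_a:z\in p_a+hC\}$ has codimension at least $n-3$ in $H_a$.

The map $h\mapsto h^{-1}(z-p_a)$ fibers $H_a$ over a sphere $S$, which consists of the points with a given norm and a given projection to $E_0$. It has dimension $3$ if $n=6$ and dimension $5$ if $n=7$. After scaling, points of $C\cap S$ satisfy $|w_j|=1$ and $w_1w_2w_3=1$.

If $n=6$, the sum $m=w_1+w_2+w_3$ is prescribed. The $w_j$ are then the roots of $X^3-mX^2+\bar mX-1$, so $C\cap S$ is finite. If $n=7$, only $\re m$ is prescribed. This is a nonconstant analytic function on a $2$-torus, so $\dim(C\cap S)\le1$. The claim follows in both cases.

Let $D=\dim(H_a\times H_b)$, and consider the triples $(z,h_a,h_b)$ with $z\in C_a\cap C_b$. Those with $z\notin E_a\cup E_b$ form a set of dimension at most
\[
n+D-2(n-3)=D+6-n.
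\]
If $z\in E_a\setminus E_b$, then $z$ lies in the fixed one-dimensional set $C_a\cap E_a$. These triples form a set of dimension at most $1+D-(n-3)<D$, and likewise with $a,b$ exchanged. Projecting to $H_a\times H_b$ proves the first assertion. The second follows from the same count, since $\dim G\le1$.
\end{proof}

\subsection{Proof of Theorem \ref{flat}(1) and (2)}
Fix $(h_a)$ as in Lemma \ref{generic}. Every point of $G$ is a singular point of $\sum_a\cu{C_a}$. Indeed, it is either the vertex of a cone, which spans $6$ dimensions, or it lies on two smooth sheets whose intersection is one-dimensional.

For (2), subdivide the graph to make it simplicial, and place its vertices in general position in $\R^7$. Then the lines $\ell_a$ belonging to different edges or isolated vertices meet only at common vertices. By Lemma \ref{generic}, two different cones meet only in the intersection of their marked rays. That intersection is an edge, a vertex, or empty. Hence the singular set of $\sum_a\cu{C_a}$ is exactly $G$.

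For (1), we first choose the orthogonal complex structure so that $E_a\ne E_b$ whenever $\ell_a\ne\ell_b$. This is a generic condition, because $E_a=E_b$ would determine $Jv_a$ up to sign. For such pairs $E_a\cap E_b$ contains at most one point. It follows also that $(C_a\cap G)\setminus\ell_a$ is finite.

Truncate $C_a$ to the closed ball about $p_a$ whose radius is slightly larger than the length of the corresponding segment. For an isolated point use a small radius. The radii can be chosen so that the boundaries of the truncated cones miss $G$, and so that the truncated marked rays of distinct collinear segments are disjoint.

The two marked rays of one segment meet exactly in that segment. If $a\ne b$ and $\ell_a=\ell_b$, then $p_a\ne p_b$, so the unmarked rays in $E_a=E_b$ contribute only finitely many intersection points. Thus the points lying on two truncated cones form a subset of $G\cup F$, with $F$ finite and disjoint from $G$.

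By Sard's theorem there is a compact neighborhood $V$ of $G$ that misses $F$ and the boundaries of the truncated cones, and whose boundary is smooth and transverse to the cones. The sum of the truncated cones, restricted to $V$, is calibrated by $\re\Omega$. It has smooth boundary and its interior singular set is $G$. \qed

\medskip
This current is a local model with the Euclidean metric and $\phi_0=\re\Omega$. Its regular part has finitely many components, since removing $G$ does not disconnect any component of a cone intersected with $V$. Its boundary is a closed oriented surface, and therefore bounds.

\section{Proof of Theorems \ref{main} and \ref{flat}(3)}\label{global}

\begin{prop}\label{glue}
Let $M$ and $\alpha$ be as in Theorem \ref{main}, and take a local model in $\R^n$. Identify $\R^n$ with an open ball in $M$. Then there are a metric $g$, a calibration $\phi$ and a calibrated multiplicity one cycle $T$ in $\alpha$ that agree near $K$ with $g_0$, $\phi_0$ and $\cu{Y}$. Moreover, $\Sing T=K$ and $\Reg T$ is connected.
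\end{prop}

The topological part of the proof follows \cite{L1}. The metric part is a version of Zhang's gluing \cite{Z}, which builds on \cite{HL2}. We include the argument because $K$ need not be stratified.

\subsection{Making the surface complete and connected}
Attach to $Y$ a compact oriented manifold bounded by $-\partial Y$, and extend the inclusion of $Y$ to a smooth map into $\R^n$. The resulting cycle lies in a ball, so it is null-homologous. Add a closed oriented manifold mapping to $M$ and representing $\alpha$. Join the finitely many components by connected sums along paths in $M$.

We obtain a connected oriented manifold $\widehat Y$ and a smooth map $f:\widehat Y\to M$ whose associated current is a cycle in $\alpha$. Outside a compact subset of $\widehat Y$, the map $f$ is the inclusion of the part of $Y$ near $K$.

We now perturb $f$ on a compact set, using general position \cite{GG}. Since $n\ge2d$, we can make $f$ an immersion with only transverse double points. Since $d+(d-2)<n$, we can also make its image miss $K$. Then $f$ is proper as a map to $M\setminus K$ and is an embedding near $K$. So there are finitely many double points, and none if $n>2d$.

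Near a double point choose coordinates in which the two branches are $\R^d\times0$ and $0\times\R^d$. Replace their unit discs by the neck
\[
\{(a(s)w,\ b(s)Aw):w\in S^{d-1},\ 0\le s\le1\}.
\]
Here $(a,b)$ is a smooth embedded arc from $(1,0)$ to $(0,1)$ in the closed first quadrant, which avoids the origin and follows the axes near its ends. The matrix $A\in O(d)$ has its determinant chosen so that the orientations match. This change takes place in a ball, so it preserves the homology class. The result is the cycle $T$.

\subsection{Extending the form}
Write $\phi_0=d\beta$, and let $\chi\in C_c^\infty(U)$ equal $1$ near $K$. Since $\alpha$ is not torsion, there is a closed form $\phi_1$ on $M$ with $T(\phi_1)=1$. It is exact on the ball $\R^n$, so after subtracting an exact form we may assume that it vanishes near $K$.

Choose a positive $d$-form $\mu$ on $\Reg T$ that equals $\phi_0$ near $K$, and put
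\[
\phi_2=\Big(\int_{\Reg T}\mu\Big)\phi_1+d(\chi\beta).
\]
On the connected oriented manifold $\Reg T$, the form $\mu-\phi_2$ has compact support and integral zero. It therefore equals $d\gamma$ for some compactly supported $\gamma$. Extend $\gamma$ to $M$ with compact support in $M\setminus K$. Then $\phi=\phi_2+d\gamma$ is closed, equals $\phi_0$ near $K$, and is positive on $\Reg T$.

\subsection{Extending the metric}
Let $\mathcal G$ be the bundle of unoriented $d$-planes over $M\setminus K$. The tangent planes of $\Reg T$ form a closed submanifold $\Lambda\subset\mathcal G$. For a metric $\widehat g$ define
\[
\Phi(P)=\phi(P)^2/|P|_{\widehat g}^2\qquad(P\in\mathcal G),
\]
where $P$ is represented by any nonzero simple $d$-vector. We first find $\widehat g$, equal to $g_0$ near $K$, such that
\begin{equation}\label{jet}
\Phi=1\quad\text{and}\quad d\Phi=0\qquad\text{at every point of }\Lambda.
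\end{equation}
Near $K$ the metric $g_0$ has this property, since there $\Phi\le1$ with equality on $\Lambda$.

For $P\in\Lambda$, the space $N_P=\{v:(\iota_v\phi)|_P=0\}$ is a complement to $P$, because $\phi|_P\neq0$. The derivative of $\Phi$ along the fiber of $\mathcal G$ vanishes at $P$ exactly when $N_P\perp P$. This is a convex condition on the metric, so a partition of unity gives a metric that satisfies it and equals $g_0$ near $K$.

Multiplying the metric by $e^{h/d}$ multiplies $\Phi$ by $e^{-h}$ and preserves orthogonality. Prescribing $h$ on $\Reg T$ gives $\Phi=1$ on $\Lambda$. Along $\Lambda$, the covector $d\Phi$ then annihilates both $T\Lambda$ and the fibers of $\mathcal G$. It is thus the pullback of a conormal field of $\Reg T$, and we cancel it by prescribing the normal derivative of $h$. Both prescriptions are zero near $K$, so we can take $h=0$ there. This gives \eqref{jet}.

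Next define a nonnegative symmetric tensor $Q$ on $M\setminus K$ by a partition of unity. In charts where $\Reg T=\{y=0\}$ use $\sum_ady_a^2+|y|^2\widehat g$, and in charts that miss $\spt T$ use $\widehat g$. Let $q(P)$ be the $\widehat g$-trace of $Q|_P$. Then $q$ vanishes exactly on $\Lambda$. On compact subsets of $\mathcal G$ it is bounded below by a positive multiple of $\operatorname{dist}(\cdot,\Lambda)^2$.

Choose open neighborhoods $W_0\Subset W_1$ of $K$ such that $(\widehat g,\phi)=(g_0,\phi_0)$ on $W_1$. By \eqref{jet} and Taylor's theorem, there is $c>0$ with $\Phi\le1+cq$ over the compact set $M\setminus W_1$. Let $\chi'\ge0$ be smooth, equal to $0$ on $W_0$ and to $1$ outside $W_1$. Put
\[
g=\widehat g+c\chi'Q .
\]
On $W_1$ we have $g\ge g_0$, so $\phi$ has comass at most one there. Outside $W_1$,
\[
|P|_g^2=|P|_{\widehat g}^2\det(I+cQ|_P)\ge|P|_{\widehat g}^2\,(1+cq(P))\ge\phi(P)^2 .
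\]
Since $Q$ vanishes on the tangent planes of $\Reg T$, the form $\phi$ calibrates $T$. This proves Proposition \ref{glue}. \qed

\subsection{Conclusion}
Theorem \ref{flat}(3) follows from Proposition \ref{glue} and the local model of Section \ref{graph}, since every $3$-dimensional class is represented by a manifold.

Propositions \ref{local} and \ref{glue} give all of Theorem \ref{main} except uniqueness. To obtain it, multiply $g$ by $1+h$, where $h\ge0$ is smooth with zero set $\spt T$. The form $\phi$ still calibrates $T$, and it now has comass less than one off $\spt T$. Any minimizer $T'$ in $\alpha$ is also calibrated by $\phi$, so $\spt T'\subset\spt T$. The manifold $\Reg T$ is connected and $K$ has $d$-dimensional measure zero. The constancy theorem \cite[4.1.31]{F} therefore gives $T'=mT$ for an integer $m$. Since $\alpha$ is not torsion, $m=1$. \qed

\section{Singular sets in ambient dimension five}\label{dimfive}

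A current is \emph{semicalibrated} by a smooth form of comass at most one, not necessarily closed, if the form equals $1$ on almost every oriented unit tangent plane. We use the theorem of De Lellis, Spadaro and Spolaor \cite{DSS}: the interior singular set of a $2$-dimensional semicalibrated integral current in a smooth Riemannian manifold is discrete.

\begin{proof}[Proof of Theorem \ref{five}]
Let $\phi$ be the calibration. Work near a point $p$, with a local orientation, and write $*\phi=\langle A\cdot,\cdot\rangle$. The endomorphism $A$ is skew-adjoint, and $\|A\|\le1$ because $\phi$ has comass at most one.

If $P$ is a calibrated $3$-plane, then $P^\perp$ has an orthonormal basis $v,v'$ with $\langle Av,v'\rangle=1$. This forces $Av=v'$ and $Av'=-v$. So $P^\perp$ lies in the $1$-eigenspace of $-A^2$, and $P$ contains all the other eigenspaces.

Choose $c\in(0,1)$ larger than every eigenvalue of $-A^2(p)$ other than $1$. Near $p$, the eigenspaces with eigenvalue below $c$ sum to a smooth subbundle. It is nonzero, because a skew-adjoint endomorphism of an odd-dimensional space has a kernel. Let $Z$ be a smooth unit section. Then $Z$ lies in every calibrated plane near $p$, so $Z\wedge\vec T=0$ almost everywhere.

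For any $3$-form $\psi$ with compact support near $p$, Cartan's formula gives
\[
T(\mathcal L_Z\psi)=\partial T(\iota_Z\psi)+T(\iota_Zd\psi)=0.
\]
Take flow-box coordinates $(s,y)\in(-\epsilon,\epsilon)\times B^4$ with $Z=\partial_s$. The current $T$ is invariant under translation in $s$ and is tangent to $\partial_s$. Slicing by $s$ gives
\[
T=\cu{(-\epsilon,\epsilon)}\times S
\]
for a $2$-dimensional integral current $S$ without boundary in $B^4$.

Identify $B^4$ with $\{s=0\}$ and give it the metric of the quotient bundle $TM/\R Z$. In this metric a simple $2$-vector $\xi$ has length $|Z\wedge\xi|$. So the restriction of $\iota_Z\phi$ to $B^4$ has comass at most one. The equality $\phi(Z\wedge\vec S)=|Z\wedge\vec S|$ holds for almost every $(s,y)$, and hence by continuity in $s$ also at $s=0$. Thus $S$ is semicalibrated, and $\Sing S$ is discrete.

Finally, $\Sing T=(-\epsilon,\epsilon)\times\Sing S$ in the flow box. This is a locally finite disjoint union of integral curves of $Z$, which proves the theorem.
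\end{proof}

\end{document}
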